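# CATEGORICITY IN $\aleph_1$ AND $\aleph_2$ AND THE EXISTENCE OF LARGER MODELS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. A class of structures is *categorical* in $\lambda$ if it has exactly one member of size $\lambda$ up to isomorphism.

We prove in ZFC that an abstract elementary class with countable Löwenheim–Skolem number which is categorical in $\aleph_1$ and $\aleph_2$ has a model of size $\aleph_3$. For such classes this answers Grossberg's question at $\lambda=\aleph_1$. It removes both the cardinal arithmetic and the categoricity in $\aleph_0$ from the first case of Shelah's theorem on three successive cardinals. We also determine exactly when an $\aleph_1$-categorical class of this kind has a model of size $\aleph_2$.

## §0. Introduction

A sentence of $L_{\omega_1,\omega}(Q)$ with exactly one model of size $\aleph_1$ has a model of size $\aleph_2$; here $Q$ means "there exist uncountably many". This theorem of Shelah ([Sh48], [Sh88]) answered a question of Baldwin. It extends to abstract elementary classes (AECs) that are categorical in $\aleph_0$ and $\aleph_1$, provided they are definable in $L_{\omega_1,\omega}$ with extra symbols [Sh88, Theorem 3.7].

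Grossberg asked how general the phenomenon is [Sh576, §0, Problem 5]. In the form given in [MVY], where it is listed as one of the two main test problems of the subject, the question reads: must an AEC $K$ that is categorical in $\lambda$ and $\lambda^+$, where $\lambda\ge{\rm LS}(K)$, have a model of size $\lambda^{++}$?

Assuming $2^{\aleph_0}<2^{\aleph_1}<2^{\aleph_2}$, Shelah obtained a model of size $\aleph_3$ for sentences of $L_{\omega_1,\omega}$ categorical in $\aleph_1,\aleph_2$ [Sh87], and for AECs categorical in $\aleph_0,\aleph_1,\aleph_2$ [Sh576]. He asked for ZFC counterparts of his results on sentences [Sh576, §0, Problem 2]. The ZFC results of [Va], [MY] and [MVY] rest on further hypotheses, such as amalgamation, stability or locality of types.

Shelah uses cardinal arithmetic to obtain amalgamation, and then stability. The bipartite graphs with countable left side studied by Goldstern, Grossberg and Kojman [GGK] show that ZFC does not allow this route. Under Martin's Axiom they yield an AEC that is categorical in every uncountable cardinal below the continuum and fails amalgamation (see 4.5). We show that the existence theorem is nevertheless true in ZFC:

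> *An AEC with ${\rm LS}(K)=\aleph_0$ which is categorical in $\aleph_1$ and $\aleph_2$ has a model of size $\aleph_3$* (Theorem 4.1).

Nothing is assumed about definability, amalgamation or the countable models. The proof shows that the class supplies the definability it needs:

> *An $\aleph_1$-categorical AEC with ${\rm LS}(K)=\aleph_0$ has a model of size $\aleph_2$ if and only if its model of size $\aleph_1$ has a filtration whose pairs fall into countably many isomorphism types* (Theorem 4.3).

The first statement also holds for sentences of $L_{\omega_1,\omega}(Q)$ (Theorem 4.4). The graphs of [GGK] show that its conclusion cannot be improved to $\aleph_4$.

Section 1 reduces the problem to finding one pair of models of a special kind. Section 2 collects facts on extending countable models of set theory. Section 3 is the main part, and shows that typical pairs of models are described by a single sentence of $L_{\omega_1,\omega}$. Section 4 derives the theorems.

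Several tools are borrowed. The argument of Section 1 is Shelah's [Sh88]. The extensions in Section 2 go back to Keisler [K1] and Hutchinson [H], and the use of two extensions without common new reals follows Baldwin and Larson [BL]. Counting types level by level is due to Morley [M]. Bounding Scott ranks by a nonstandard ordinal follows Nadel [N] and Shelah [Sh48]. These methods normally apply to definable classes. The new steps are Lemma 3.2, which applies them to an arbitrary class, and Lemmas 3.6 and 3.7, which carry the resulting sentence back to uncountable pairs.

**0.1 NOTATION:**

(1) An *AEC* is a class $K$ of structures in a vocabulary $\tau$, with a partial order $\le$ that refines the substructure relation. Both are invariant under isomorphism, and the following hold.

- *Unions:* the union of a $\le$-increasing chain is in $K$ and is a $\le$-extension of each member.
- *Smoothness:* if each member of such a chain is $\le B$, then so is the union.
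- *Coherence:* if $A\subseteq B$, $A\le C$ and $B\le C$, then $A\le B$.
- There is an infinite $\lambda\ge|\tau|$ such that every subset $Y$ of any $B\in K$ is contained in some $A\le B$ of size at most $|Y|+\lambda$. The least such $\lambda$ is ${\rm LS}(K)$.

Chains may be indexed by any linear order. This is equivalent to the usual formulation with continuous well-ordered chains.

(2) $I(\lambda,K)$ is the number of isomorphism types of members of size $\lambda$. We write $A<B$ if $A\le B$ and $A\ne B$.

(3) The *pair* $(B,A)$ is the structure $B$ expanded by a predicate for its substructure $A$. It is *strong* if $A\le B$.

(4) A *filtration* of a structure $B$ of regular uncountable size $\kappa$ is a continuous increasing sequence $\langle B_\alpha:\alpha<\kappa\rangle$ of smaller substructures with union $B$. If $B\in K$ and ${\rm LS}(K)<\kappa$, we take $B_\alpha\le B$. Any two filtrations agree on a club. If $(B,A)$ satisfies a sentence of $L_{\omega_1,\omega}$, then so does $(B_\alpha,B_\alpha\cap A)$ for club many $\alpha$.

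(5) $(\mathfrak A,\bar a)\equiv_\rho(\mathfrak B,\bar b)$ means that $\bar a$ and $\bar b$ satisfy the same atomic formulas, and that for all $\sigma<\rho$ and $a\in\mathfrak A$ there is $b\in\mathfrak B$ with $(\mathfrak A,\bar aa)\equiv_\sigma(\mathfrak B,\bar bb)$, and vice versa. We write $\equiv_\infty$ if this holds for all $\rho$, or equivalently if the tuples are related by a back-and-forth system. A countable structure in a countable vocabulary has a *Scott sentence* in $L_{\omega_1,\omega}$. Its models are the structures $\equiv_\infty$ to the given one, and all its countable models are isomorphic.

We shall use the undefinability of well ordering ([L]; see also [K2]).

**0.2 Theorem** (López-Escobar): Suppose that $\varphi\in L_{\omega_1,\omega}$ implies that $<$ linearly orders $U$, and that every countable ordinal embeds into $(U,<)$ in some model of $\varphi$. Then $\varphi$ has a countable model in which $(U,<)$ is not well ordered.

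## §1. When Is There a Larger Model?

Let $K$ be an AEC and let $\lambda\ge{\rm LS}(K)$.

**1.1 Definition:**

(1) A *triple* is $(A,B,a)$, where $A<B$ have size $\lambda$ and $a\in B\setminus A$. It is *maximal* if there is no triple $(A',B',a)$ with $A<A'$ and $B\le B'$.

(2) A pair $(B,A)$ with $A<B$ is *coreless* if $A=\bigcap\{A':A<A'\le B\}$.

In a maximal triple, the element $a$ cannot be avoided when $A$ is enlarged. In a coreless pair every new element can be avoided. A class with both has many models.

**1.2 Lemma** (Shelah): Suppose that $K$ is categorical in $\lambda$, has a coreless pair of models of size $\lambda$, and satisfies $I(\lambda^+,K)<2^{\lambda^+}$. Then there are $A<B$ of size $\lambda^+$. If $K$ is also categorical in $\lambda^+$, then it has a model of size $\lambda^{++}$.

*Proof:* Let $(B^*,A^*)$ be coreless, and suppose that $(A,B,a)$ is a maximal triple. For $S\subseteq\lambda^+$, use categoricity in $\lambda$ to build a continuous $\le$-increasing chain $\langle W^S_\beta:\beta<\lambda^+\rangle$ such that $(W^S_{\beta+1},W^S_\beta)$ is isomorphic to $(B,A)$ for $\beta\in S$, and to $(B^*,A^*)$ for $\beta\notin S$. Let $W^S$ be its union. We claim that
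$$\beta\in S\iff W^S_\beta\ne\bigcap\{A': W^S_\beta<A'\le W^S,\ |A'|=\lambda\}.\tag{$*$}$$

If $\beta\notin S$, the models $A'\le W^S_{\beta+1}$ already have intersection $W^S_\beta$. If $\beta\in S$, let $a_\beta\in W^S_{\beta+1}$ correspond to $a$. Given $A'$ as in $(*)$, choose $B'\le W^S$ of size $\lambda$ containing $A'\cup W^S_{\beta+1}$. By coherence $A'\le B'$ and $W^S_{\beta+1}\le B'$, so maximality gives $a_\beta\in A'$. This proves $(*)$.

An isomorphism from $W^S$ onto $W^T$ maps $W^S_\beta$ onto $W^T_\beta$ for club many $\beta$. By $(*)$, the set $S\mathbin\triangle T$ is then nonstationary. There are $2^{\lambda^+}$ subsets of $\lambda^+$ modulo nonstationary sets, so $I(\lambda^+,K)=2^{\lambda^+}$, contrary to assumption.

Thus no triple is maximal. Start with any triple and extend it $\lambda^+$ times, enlarging the first coordinate at each step. At limits take unions, which are triples by smoothness. The result is a pair $A<B$ of size $\lambda^+$.

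If $K$ is categorical in $\lambda^+$, every model of that size therefore has a proper extension of the same size. A strictly increasing chain of length $\lambda^{++}$ gives the last assertion. $\square_{1.2}$

It remains to find coreless pairs. They will come from the cut between the standard and the nonstandard ordinals of a model of set theory.

## §2. Stretching countable models of set theory

Let $\chi=(2^{\aleph_2})^+$, and let $\kappa$ be $\omega_1$ or $\omega_2$. From now on vocabularies are countable and coded by natural numbers, and the structures we start from have universes contained in $\omega_2$. The letter $X$ denotes a countable elementary submodel of $(H(\chi),\in)$ containing the vocabulary and the other objects under discussion.

For $\mathcal M\succ X$ and $a\in\mathcal M$, put $a^{\mathcal M}=\{b:\mathcal M\models b\in a\}$. Call $\mathcal N\succ\mathcal M$ *$\kappa$-conservative* if $a^{\mathcal N}=a^{\mathcal M}$ whenever $\mathcal M\models|a|<\kappa$. This relation is transitive and is preserved by unions of chains.

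Let $\mathcal M$ be $\kappa$-conservative over $X$. Then $\mathcal M$ has only the standard natural numbers. We say that a real $r\subseteq\omega$ is *in* $\mathcal M$ if $r=a^{\mathcal M}$ for some $a$. A structure $A$ in the sense of $\mathcal M$ determines an actual structure $A^{\mathcal M}$, and isomorphisms in the sense of $\mathcal M$ determine actual isomorphisms. If $\varphi\in X$ is a formula of $L_{\omega_1,\omega}$, its conjunctions acquire no new members in $\mathcal M$. By induction on $\varphi$, the model $\mathcal M$ computes the truth of $\varphi$ in $A^{\mathcal M}$ correctly.

**2.1 Lemma:** Let $\mathcal M$ be countable and $\kappa$-conservative over $X$, and let $\mathcal M\models$ "$S\subseteq\kappa$ is stationary". Let $Z$ be a countable set of reals, none of which is in $\mathcal M$. Then there are a countable $\kappa$-conservative $\mathcal N\succ\mathcal M$ and $c\in S^{\mathcal N}$ such that $c^{\mathcal N}=\kappa^{\mathcal M}$ and no member of $Z$ is in $\mathcal N$.

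*Proof:* Choose sets $S=S_0\supseteq S_1\supseteq\cdots$, each stationary in $\mathcal M$, to meet the following countably many requirements.

1. For each $f:\kappa\to\kappa$ in $\mathcal M$ there is $n$ such that either $f$ is constant on $S_n$, or $f(\alpha)\ge\alpha$ throughout $S_n$.
2. For each $f:\kappa\to\mathcal P(\omega)$ in $\mathcal M$ and each $z\in Z$ there are $n,k$ such that $f(\alpha)$ and $z$ disagree at $k$ for all $\alpha\in S_n$.

Fodor's lemma in $\mathcal M$ lets us meet (1). If (2) could not be met below a stationary set $T$, then
$$z=\{k:\mathcal M\models\text{“}\{\alpha\in T:k\in f(\alpha)\}\text{ is stationary”}\},$$
and $z$ would be in $\mathcal M$.

By (1), applied to characteristic functions, the sets $S_n$ generate an ultrafilter on the subsets of $\kappa$ in $\mathcal M$. Let $\mathcal N$ be the ultrapower of $\mathcal M$ formed from the functions in $\mathcal M$ with domain $\kappa$. Łoś's theorem holds because $H(\chi)$ contains the necessary choice functions. We identify $\mathcal M$ with the constant functions.

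Let $c$ be the class of the identity, so $c\in S^{\mathcal N}$. As each $S_n$ is unbounded, $c$ lies above all members of $\kappa^{\mathcal M}$. By (1) it has no other predecessors. If $\mathcal M\models|a|<\kappa$, then $\mathcal M$ has an injection of $a$ into a member of $\kappa^{\mathcal M}$, so $a$ gets no new members. Finally, (2) keeps the members of $Z$ out of $\mathcal N$. $\square_{2.1}$

**2.2 Lemma:** Let $\mathcal M$ and $S$ be as in 2.1. There are a $\kappa$-conservative $\mathcal M^*\succ\mathcal M$ of size $\aleph_1$ and an increasing sequence $\langle c_i:i<\omega_1\rangle$ in $S^{\mathcal M^*}$ such that:

1. $a^{\mathcal M^*}$ is countable if and only if $\mathcal M^*\models|a|<\kappa$;
2. if $\langle A_\alpha:\alpha<\kappa\rangle$ is a filtration of $A$ in $\mathcal M$, then $\langle A_{c_i}^{\mathcal M^*}:i<\omega_1\rangle$ is a filtration of $A^{\mathcal M^*}$.

Moreover, there are two such extensions whose common reals are all in $\mathcal M$.

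We call $\mathcal M^*$ a *$\kappa$-stretching of $\mathcal M$ along $S$*. When $S$ is not mentioned, $S=\kappa$.

*Proof:* Build a continuous chain $\langle\mathcal M_i:i<\omega_1\rangle$ with $\mathcal M_0=\mathcal M$, obtaining $\mathcal M_{i+1}$ and $c_i$ from $\mathcal M_i$ by 2.1. The union $\mathcal M^*$ is $\kappa$-conservative over each $\mathcal M_i$. A set of size less than $\kappa$ in $\mathcal M^*$ thus has all its members in some $\mathcal M_i$. Any other set contains an injective image of all the $c_i$. This gives (1).

The predecessors of $c_i$ in $\mathcal M^*$ are the members of $\kappa^{\mathcal M_i}$. Hence $c_i$ is a limit ordinal there, and $A_{c_i}^{\mathcal M^*}=A^{\mathcal M_i}$. This gives (2).

For the last assertion, build two chains alternately. When extending one of them, let $Z$ consist of the reals that have appeared so far in the other and are not in $\mathcal M$. $\square_{2.2}$

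Call an ordinal of $\mathcal M$ *standard* if its predecessors are well ordered. There is never a least nonstandard ordinal.

**2.3 Lemma:** $X$ has a countable $\kappa$-conservative extension with a nonstandard ordinal below $\kappa$.

*Proof:* The $\kappa$-conservative extensions of $X$ are the models of one sentence of $L_{\omega_1,\omega}$. It is the conjunction of the elementary diagram of $X$ with the sentences $\forall x\,(x\in a\to\bigvee_{b\in a\cap X}x=b)$, for $a\in X$ of size less than $\kappa$. By 2.2 it has a model with an increasing $\omega_1$-sequence below $\kappa$. Apply 0.2. $\square_{2.3}$

**2.4 Lemma:** Let $\langle A_\xi:\xi<\omega_1\rangle\in X$ be a strictly increasing chain of structures. Let $\mathcal M$ be an $\omega_1$-conservative extension of $X$ with a nonstandard ordinal below $\omega_1$. Suppose that the structures $A_s^{\mathcal M}$, for $s\in\omega_1^{\mathcal M}$, form a $\le$-increasing chain of models of size $\lambda$ in an AEC $K$. Then $K$ has a coreless pair of models of size $\lambda$.

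*Proof:* Let $A$ be the union of the $A_s^{\mathcal M}$ for standard $s$. For nonstandard $t$ we have $A\le A_t^{\mathcal M}$ by smoothness. The inclusion is proper, since there is a smaller nonstandard ordinal.

Fix a nonstandard $t_0\in\omega_1^{\mathcal M}$ and put $B=A_{t_0}^{\mathcal M}$. Given $x\in B\setminus A$, let $s$ be the least ordinal, in the sense of $\mathcal M$, with $x\in A_s$. It is nonstandard, so there is a nonstandard $t<s$. Then $A<A_t^{\mathcal M}\le B$ and $x\notin A_t^{\mathcal M}$. Hence $(B,A)$ is coreless. $\square_{2.4}$

## §3. The number of pairs in an $\aleph_1$-categorical class

Throughout this section $K$ is an AEC with ${\rm LS}(K)=\aleph_0$ which is categorical in $\aleph_1$ and has a model of size $\aleph_2$.

The obstacle to using 2.4 is that the relation $\le$ is arbitrary. An extension of $X$ may be wrong about which of its pairs are strong. We first stretch $\omega_2$, leaving $\omega_1$ alone, and check that this makes no mistakes along one particular chain. Categoricity then lets us compare different stretchings. The comparison produces a sentence that guarantees that a countable pair is strong, and with that sentence we shall be able to stretch $\omega_1$ in Section 4.

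**3.1 Notation:** Inside a model of size $\aleph_2$, choose $N<N'$ of size $\aleph_1$. Fix filtrations $\langle M_\delta:\delta<\omega_1\rangle$ of $N$ and $\langle M'_\delta:\delta<\omega_1\rangle$ of $N'$ with $M_\delta=M'_\delta\cap N$. By coherence, $M_\delta\le M'_\delta$.

By categoricity, there is a continuous $\le$-increasing chain $\langle N_\alpha:\alpha<\omega_2\rangle$ with
$$(N_{\alpha+1},N_\alpha)\cong(N',N)\qquad\text{for all }\alpha<\omega_2.$$
Let $W$ be its union. In this section $X$ always contains these three sequences.

**3.2 Lemma:** If $\mathcal N$ is an $\omega_2$-conservative extension of $X$, then the structures $N_s^{\mathcal N}$, for $s\in\omega_2^{\mathcal N}$, form a $\le$-increasing chain of countable members of $K$.

*Proof:* We first prove a statement that does not mention $K$.

> $(\dagger)$ For all $\alpha\le\beta<\omega_2$ there are isomorphisms $g:N\to N_\alpha$ and $h:N\to N_\beta$ with the following property. For unboundedly many $\delta<\omega_1$ there is a continuous increasing chain $\langle P_\eta:\eta\le\xi\rangle$, with $\xi<\omega_1$, such that $P_0=g[M_\delta]$, $P_\xi=h[M_\delta]$, and $(P_{\eta+1},P_\eta)\cong(M'_\delta,M_\delta)$ for all $\eta<\xi$.

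Choose any isomorphisms $g,h$. Let $Y\prec H(\chi)$ be countable and contain $\alpha,\beta,g,h$ and the sequences of 3.1. Put $\delta=Y\cap\omega_1$; unboundedly many $\delta$ arise in this way. Then $N\cap Y=M_\delta$ and $N'\cap Y=M'_\delta$.

Consider the chain of the structures $N_\zeta\cap Y$ for $\zeta\in Y\cap[\alpha,\beta]$. It leads from $g[M_\delta]$ to $h[M_\delta]$. The index following $\zeta$ is $\zeta+1$, and $Y$ contains an isomorphism of $(N',N)$ onto $(N_{\zeta+1},N_\zeta)$. So each step is isomorphic to $(M'_\delta,M_\delta)$. If an index $\zeta>\alpha$ has no immediate predecessor among the indices, it is a limit ordinal. By elementarity, each member of $N_\zeta\cap Y$ then lies in $N_{\zeta'}$ for an index $\zeta'<\zeta$. So the chain is continuous, and $(\dagger)$ follows.

Now $(\dagger)$ holds in $\mathcal N$ by elementarity. Put $\gamma=X\cap\omega_1$. Conservativity gives $\omega_1^{\mathcal N}=\gamma$ and $N^{\mathcal N}=M_\gamma$, and it leaves $M_\delta$ and $M'_\delta$ unchanged for $\delta<\gamma$.

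Let $s\le t$ be in $\omega_2^{\mathcal N}$, and let $g,h$ be given by $(\dagger)$ in $\mathcal N$. They induce actual isomorphisms of $M_\gamma$ onto $N_s^{\mathcal N}$ and $N_t^{\mathcal N}$. These structures are therefore countable members of $K$.

Each chain given by $(\dagger)$ in $\mathcal N$ is indexed by an actual ordinal $\xi<\gamma$ and is actually continuous. Its steps are isomorphic to a strong pair $(M'_\delta,M_\delta)$. By the union axiom,
$$g[M_\delta]\le h[M_\delta]\le h[M_\gamma]=N_t^{\mathcal N}$$
for unboundedly many $\delta<\gamma$. The models $g[M_\delta]$ form a $\le$-increasing chain with union $N_s^{\mathcal N}$. Smoothness gives $N_s^{\mathcal N}\le N_t^{\mathcal N}$. $\square_{3.2}$

**3.3 Corollary:** Let $\mathcal M$ be countable and $\omega_2$-conservative over $X$, and let $\mathcal M^*$ be an $\omega_2$-stretching of $\mathcal M$ along any stationary set. Then for club many $\delta<\omega_1$,
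$$(N,M_\delta)\cong(W^{\mathcal M^*},N_{c_\delta}^{\mathcal M^*}).$$

*Proof:* By 2.2 and 3.2, the structure $W^{\mathcal M^*}$ has size $\aleph_1$ and is the union of a $\le$-increasing chain. So it belongs to $K$ and is isomorphic to $N$. An isomorphism matches the two filtrations on a club. $\square_{3.3}$

For a set $\Phi$ of formulas, the *$\Phi$-type* of a tuple is the set of members of $\Phi$ that it satisfies.

**3.4 Lemma:** Let $\Phi$ be a countable set of formulas of $L_{\omega_1,\omega}$ in the vocabulary of pairs. There is a club $C\subseteq\omega_1$ such that the pairs $(N,M_\delta)$, $\delta\in C$, together realize only countably many $\Phi$-types.

*Proof:* Choose $X$ containing an enumeration of $\Phi$, and use the enumeration to view $\Phi$-types as reals. By 2.2, take two $\omega_2$-stretchings of $X$ whose common reals are in $X$. Let $C$ be a club on which 3.3 holds for both.

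Let $\delta\in C$. A $\Phi$-type realized in $(N,M_\delta)$ is realized in a pair belonging to each of the two stretchings. Each of them computes that type correctly. So the type is a real in both, and hence lies in the countable set $X$. $\square_{3.4}$

**3.5 Corollary:** For each $\rho<\omega_1$ there is a club $C_\rho$ such that the structures $(N,M_\delta,\bar a)$, with $\delta\in C_\rho$ and $\bar a$ a finite tuple from $N$, fall into countably many $\equiv_\rho$-classes.

*Proof:* We use induction on $\rho$. Let $D=\bigcap_{\sigma<\rho}C_\sigma$, with $D=\omega_1$ if $\rho=0$, and consider only $\delta\in D$.

By induction on $\sigma<\rho$, each $\equiv_\sigma$-class is defined, among these structures, by a formula of $L_{\omega_1,\omega}$. Indeed, a class is determined by its atomic formulas and by the truth values of the formulas $\exists y\,\varphi(\bar x,y)$, where $\varphi$ defines a class of a lower level. There are only countably many such $\varphi$.

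In the same way, the $\equiv_\rho$-class of a tuple is determined by its length and its $\Phi$-type, for a countable set $\Phi$. Apply 3.4 and intersect the resulting club with $D$. $\square_{3.5}$

The main lemma passes from each countable level to all levels at once.

**3.6 Lemma:** There is a sentence $\theta$ of $L_{\omega_1,\omega}$ such that:

1. $\theta$ has countably many countable models up to isomorphism, and each is a strong pair in $K$;
2. $(N,M_\delta)\models\theta$ for club many $\delta<\omega_1$.

*Proof:* By 2.3, take a countable $\omega_2$-conservative extension of $X$ with a nonstandard ordinal below $\omega_2$. Let $\mathcal M^*$ be an $\omega_2$-stretching of it. The standard ordinals of $\mathcal M^*$ all lie below that nonstandard ordinal, which has countably many predecessors. So their order type $\rho$ is countable.

We claim that $\equiv_\rho$ implies $\equiv_\infty$ among the structures
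$$(W^{\mathcal M^*},N_s^{\mathcal M^*},\bar a),\qquad s\in\omega_2^{\mathcal M^*}.$$
The model $\mathcal M^*$ has its own relations $\equiv_r$ on these structures, for $r\in\omega_2^{\mathcal M^*}$. By induction, for standard $r$ they agree with the actual relations.

Suppose that two of the structures are $\equiv_\rho$. Then $\mathcal M^*$ satisfies that they are $\equiv_r$, for every standard $r$. If this fails for some $r$, the least such $r$ in the sense of $\mathcal M^*$ is nonstandard, and there is a nonstandard ordinal below it. In either case they are $\equiv_r$ in $\mathcal M^*$ for some nonstandard $r$. The relation "$\equiv_r$ in $\mathcal M^*$ for some nonstandard $r$" has the back-and-forth property, because there is no least nonstandard ordinal. This proves the claim.

Let $C$ be the intersection of $C_\rho$ with the club given by 3.3 for $\mathcal M^*$. By the claim, the structures $(N,M_\delta,\bar a)$ with $\delta\in C$ fall into countably many $\equiv_\infty$-classes.

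Fix $\delta\in C$. As there are only countably many classes, a closing-off argument gives $\gamma>\delta$ with the following property: for every tuple $\bar a$ from $M_\gamma$ and every $b\in N$, there is $b'\in M_\gamma$ with
$$(N,M_\delta,\bar ab)\equiv_\infty(N,M_\delta,\bar ab').$$
Relate a tuple from $M_\gamma$ to a tuple from $N$ when they are $\equiv_\infty$ in $(N,M_\delta)$. This is a back-and-forth system between $(M_\gamma,M_\delta)$ and $(N,M_\delta)$. So $(N,M_\delta)$ satisfies the Scott sentence of the countable strong pair $(M_\gamma,M_\delta)$.

Choose one such Scott sentence for each of the countably many $\equiv_\infty$-classes of pairs $(N,M_\delta)$, $\delta\in C$. Let $\theta$ be their disjunction. $\square_{3.6}$

The same sentence also describes uncountable pairs.

**3.7 Lemma:** Let $\theta$ be as in 3.6.

1. $N$ has a filtration $\langle P_\delta:\delta<\omega_1\rangle$ with $(P_\gamma,P_\delta)\models\theta$ for all $\delta<\gamma$.
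2. There is a strictly $\le$-increasing chain $\langle A_\xi:\xi<\omega_1\rangle$ of models of size $\aleph_1$ with $(A_\zeta,A_\xi)\models\theta$ for all $\xi<\zeta$.

*Proof:* For each $\delta$ in the club of 3.6(2), we have $(M_\gamma,M_\delta)\models\theta$ for club many $\gamma$. A diagonal intersection gives (1).

For (2), suppose that $S=\{\alpha<\omega_2:(W,N_\alpha)\models\neg\theta\}$ is stationary. Take $X$ containing $\theta$ and $S$, and let $\mathcal M^*$ be an $\omega_2$-stretching of $X$ along $S$. Then $(W^{\mathcal M^*},N_{c_\delta}^{\mathcal M^*})\models\neg\theta$ for every $\delta<\omega_1$. This contradicts 3.3 and 3.6(2).

So $(W,N_\alpha)\models\theta$ for club many $\alpha$. As in (1), there is a club $E\subseteq\omega_2$ with $(N_\beta,N_\alpha)\models\theta$ for all $\alpha<\beta$ in $E$. Take the models indexed by the first $\omega_1$ members of $E$. $\square_{3.7}$

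## §4. The existence of larger models in ZFC

We can now prove the main result.

**4.1 Theorem:** Let $K$ be an AEC with ${\rm LS}(K)=\aleph_0$ which is categorical in $\aleph_1$.

1. If $K$ is categorical in $\aleph_2$, then $K$ has a model of size $\aleph_3$.
2. If $1\le I(\aleph_2,K)<2^{\aleph_2}$, then some model of size $\aleph_2$ has a proper $\le$-extension.

Both parts follow from Lemma 1.2, with $\lambda=\aleph_1$, and the next lemma.

**4.2 Lemma:** If ${\rm LS}(K)=\aleph_0$, and $K$ is categorical in $\aleph_1$ and has a model of size $\aleph_2$, then $K$ has a coreless pair of models of size $\aleph_1$.

*Proof:* Take $\theta$ and $\langle A_\xi:\xi<\omega_1\rangle$ from 3.6 and 3.7. Each $A_\xi$ is isomorphic to $N$, so it has a filtration as in 3.7(1). Using 3.7(2) and passing to a club, we obtain:

> $(\ddagger)$ For all $\xi<\zeta<\omega_1$ there are continuous increasing chains $\langle P_u:u<\omega_1\rangle$ and $\langle Q_u:u<\omega_1\rangle$ of countable structures, with unions $A_\xi$ and $A_\zeta$, such that $(P_v,P_u)$, $(Q_v,Q_u)$ and $(Q_u,P_u)$ satisfy $\theta$ for all $u<v<\omega_1$.

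Let $X$ contain $\theta$ and $\langle A_\xi:\xi<\omega_1\rangle$. By 2.3 and 2.2, there is an $\omega_1$-stretching $\mathcal M^*$ of a countable $\omega_1$-conservative extension of $X$, with a nonstandard ordinal below $\omega_1$. The statement $(\ddagger)$ holds in $\mathcal M^*$.

Apply it to $s<t$ in $\omega_1^{\mathcal M^*}$, and interpret all the structures in $\mathcal M^*$. By 2.2(1), the $P_u$ and $Q_u$ are actually countable, while $A_s$ and $A_t$ have size $\aleph_1$. The pairs listed in $(\ddagger)$ actually satisfy $\theta$, so they are strong by 3.6(1).

By the union axiom, $A_s$ and $A_t$ belong to $K$, and $P_u\le Q_u\le A_t$ for every $u$. By smoothness, $A_s\le A_t$. Lemma 2.4 now gives a coreless pair. $\square_{4.2,\ 4.1}$

Next comes the criterion for a model of size $\aleph_2$. The implication from (2) to (1) is an adaptation of Shelah's argument for definable classes. The converse shows that this much definability is also necessary.

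**4.3 Theorem:** Let $K$ be an AEC with ${\rm LS}(K)=\aleph_0$ which is categorical in $\aleph_1$, and let $N$ be its model of size $\aleph_1$. The following are equivalent:

1. $K$ has a model of size $\aleph_2$;
2. $N$ has a filtration $\langle M_\delta:\delta<\omega_1\rangle$ such that the pairs $(M_\gamma,M_\delta)$, $\delta<\gamma$, fall into countably many isomorphism types.

*Proof:* Lemmas 3.6(1) and 3.7(1) show that (1) implies (2).

Assume (2). The $M_\delta$ have only countably many Scott sentences. The model $N$ satisfies one of them, say $\sigma$, since otherwise club many $M_\delta$ would satisfy none. Let $\mathcal F$ be a countable fragment of $L_{\omega_1,\omega}$ containing $\sigma$.

Let $K'$ consist of the models of $\sigma$ in $K$. Put $A\le'B$ if $A\le B$ and $A$ is an $\mathcal F$-elementary substructure of $B$. Then $K'$ is an AEC with ${\rm LS}(K')=\aleph_0$, and it is categorical in $\aleph_0$ and $\aleph_1$.

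Passing to a club, assume that the filtration is strictly increasing and that $M_\delta\le'N$ for all $\delta$. Let $\theta$ be the disjunction of the countably many Scott sentences of the pairs $(M_\gamma,M_\delta)$. Every countable model of $\theta$ is a strong pair in $K'$.

Let $X$ contain $\theta$ and the filtration, and let $\mathcal M$ be given by 2.3 for $\kappa=\omega_1$. For $s<t$ in $\omega_1^{\mathcal M}$, the countable pair $(M_t^{\mathcal M},M_s^{\mathcal M})$ satisfies $\theta$. By 2.4, $K'$ has a countable coreless pair. Lemma 1.2, applied to $K'$ with $\lambda=\aleph_0$, gives a model of size $\aleph_2$. $\square_{4.3}$

Theorem 4.1 covers sentences of $L_{\omega_1,\omega}$. Sentences with the quantifier $Q$ need a separate argument, which does not use Section 3.

**4.4 Theorem:** A sentence $\psi$ of $L_{\omega_1,\omega}(Q)$ which is categorical in $\aleph_1$ and $\aleph_2$ has a model of size $\aleph_3$.

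*Proof:* Let $\mathcal F$ be a countable fragment containing $\psi$, and let $K$ be the class of uncountable models of $\psi$. Put $A\le B$ if $A$ is an $\mathcal F$-elementary substructure of $B$, and every countable subset of $A$ defined by an $\mathcal F$-formula with parameters in $A$ gets no new members in $B$. This is an AEC with ${\rm LS}(K)=\aleph_1$.

Inside the model of size $\aleph_2$, choose a strictly $\le$-increasing $\omega_1$-chain of models of size $\aleph_1$. Let $X$ contain this chain and $\mathcal F$, and take $\mathcal M^*$ as in the proof of 4.2. By 2.2(1), $\mathcal M^*$ is correct about countability. Hence it evaluates $\mathcal F$-formulas correctly, and it is correct about $\le$. Lemma 2.4 gives a coreless pair of size $\aleph_1$, and Lemma 1.2 applies. $\square_{4.4}$

We return to bipartite graphs, which show that the conclusion of 4.1(1) is the best possible in ZFC. The following class is essentially the example of [Sh88, §6].

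**4.5 Remark:** Let $K$ consist of the bipartite graphs with a countably infinite left side, together with an equivalence relation dividing the nonempty right side into countable blocks, such that:

- for any two disjoint finite sets of right vertices, infinitely many left vertices are joined to all of the first and none of the second;
- for any two disjoint finite sets of left vertices, every block has infinitely many vertices joined to all of the first and none of the second.

Put $A\le B$ if $A$ is a substructure of $B$ with the same left side, and each block of $A$ is a block of $B$. This is an AEC with ${\rm LS}(K)=\aleph_0$.

By [GGK, 1.5 and 3.3], $K$ has a model of size $2^{\aleph_0}$. It has no larger one, since distinct right vertices have distinct neighborhoods. Amalgamation fails: given a model with two blocks, complement the neighborhoods of all vertices of the second block. The old and the new model cannot be amalgamated over the submodel determined by the first block.

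The proof of [GGK, Theorem 3.1] uses only the two displayed properties and produces an isomorphism that respects blocks. So under Martin's Axiom, $K$ is categorical in every uncountable cardinal below $2^{\ale_0}$. In particular, if Martin's Axiom holds and $2^{\aleph_0}=\aleph_3$, then $K$ is categorical in $\aleph_1$ and $\aleph_2$ and has no model of size $\aleph_4$.

The method has limits. Stretching a countable model produces coreless pairs of size at most $\aleph_1$, so we do not decide whether categoricity in $\aleph_1$, $\aleph_2$ and $\aleph_3$ implies in ZFC that there is a model of size $\aleph_4$. Nor do we treat classes with uncountable Löwenheim–Skolem number, apart from the definable ones in 4.4.

## References

[BL] J. T. Baldwin and P. B. Larson, *Iterated elementary embeddings and the model theory of infinitary logic*, **Ann. Pure Appl. Logic** 167 (2016), 309–334.

[GGK] M. Goldstern, R. Grossberg and M. Kojman, *Infinite homogeneous bipartite graphs with unequal sides*, **Discrete Math.** 149 (1996), 69–82. Numbering as in arXiv:math/9409204.

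[H] J. E. Hutchinson, *Elementary extensions of countable models of set theory*, **J. Symbolic Logic** 41 (1976), 139–145.

[K1] H. J. Keisler, *Logic with the quantifier "there exist uncountably many"*, **Ann. Math. Logic** 1 (1970), 1–93.

[K2] H. J. Keisler, **Model Theory for Infinitary Logic**, North-Holland, 1971.

[L] E. G. K. López-Escobar, *On defining well-orderings*, **Fund. Math.** 59 (1966), 13–21.

[M] M. Morley, *The number of countable models*, **J. Symbolic Logic** 35 (1970), 14–18.

[MVY] M. Mazari-Armida, S. Vasey and W. Yang, *On stability and existence of models in abstract elementary classes*, arXiv:2406.15263.

[MY] M. Mazari-Armida and W. Yang, *Building models in small cardinals in local abstract elementary classes*, arXiv:2310.14474.

[N] M. Nadel, *Scott sentences and admissible sets*, **Ann. Math. Logic** 7 (1974), 267–294.

[Sh48] S. Shelah, *Categoricity in $\aleph_1$ of sentences in $L_{\omega_1,\omega}(Q)$*, **Israel J. Math.** 20 (1975), 127–148.

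[Sh87] S. Shelah, *Classification theory for nonelementary classes, I. The number of uncountable models of $\psi\in L_{\omega_1,\omega}$*, Parts A and B, **Israel J. Math.** 46 (1983), 212–273.

[Sh88] S. Shelah, *Classification of nonelementary classes, II. Abstract elementary classes*, in **Classification Theory**, Lecture Notes in Math. 1292, Springer, 1987, 419–497.

[Sh576] S. Shelah, *Categoricity of an abstract elementary class in two successive cardinals*, **Israel J. Math.** 126 (2001), 29–128.

[Va] S. Vasey, *On categoricity in successive cardinals*, **J. Symbolic Logic** 87 (2022), 545–563.
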